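\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cv}{\mathsf c}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\nin}{n_{\mathrm{in}}}
\newcommand{\Tk}{T_{\mathrm{kin}}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dirac}{\boldsymbol\delta}

\begin{document}
\title{Derivation of the wave kinetic equation: The endpoint scaling law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deng and Hani derived the wave kinetic equation from the cubic Schr\"odinger equation in dimension $d\geq3$ when the coupling constant $\alpha$ and the box size $L$ are related by $\alpha=L^{-\gamma}$, $0<\gamma<1$. We treat the endpoint $\gamma=0$, up to a small multiple of the kinetic time.

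For Gaussian data, we derive the equation with high probability on boxes of superpolynomial size, up to $L=\exp(c|\log\alpha|^8)$ when the spectrum decays exponentially. With no upper bound on $L$, we derive it conditionally on the solution being bounded by a power of $1/\alpha$. We prove that this condition costs less than any power of $\alpha$ per unit volume. One may then let $L\to\infty$ before $\alpha\to0$, which produces homogeneous random solutions on $\Rb^d$ that follow the wave kinetic equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setup and the main results}
We keep the normalizations of \cite{DH23}. Let $d\geq3$, $\Tb_L^d=(\Rb/L\Zb)^d$, $\Zb_L^d=(L^{-1}\Zb)^d$ and $\Delta=\frac1{2\pi}\sum_j\partial_{x_j}^2$. The microscopic equation is
\begin{equation}\label{nls}\tag{NLS}
(i\partial_t-\Delta)u+\alpha|u|^2u=0,\qquad u(0)=\uin,\qquad x\in\Tb_L^d .
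\end{equation}
Fourier coefficients are defined by $u(x)=L^{-d/2}\sum_{k\in\Zb_L^d}\widehat u(k)e^{2\pi ik\cdot x}$. The data are
\begin{equation}\label{data}\tag{DAT}
\widehat{\uin}(k)=\sqrt{\nin(k)}\,g_k,
\end{equation}
where the \emph{spectrum} $\nin\geq0$ is a Schwartz function and the $g_k$ are independent standard complex Gaussians. The kinetic time is $\Tk=1/(2\alpha^2)$. We regard $\alpha$ and $L$ as independent parameters.

\subsubsection{The wave kinetic equation}
Let $n(\tau,k)$ be the solution, with $n(0)=\nin$, of
\begin{multline}\label{wke}\tag{WKE}
\partial_\tau n(k)=\int_{(\Rb^d)^3}\big(n_1n_2n_3-nn_2n_3+n_1nn_3-n_1n_2n\big)\\
\times\dirac(k_1-k_2+k_3-k)\,\dirac(|k_1|^2-|k_2|^2+|k_3|^2-|k|^2)\dd k_1\dd k_2\dd k_3,
\end{multline}
where $n=n(\tau,k)$ and $n_j=n(\tau,k_j)$.

\subsubsection{The main results}
Put
\[
\Nc(\alpha)=\min\Big\{|\log\alpha|^8,\ -\log\sup_{|k|\geq1/\alpha}\nin(k)\Big\}.
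\]
Since $\nin$ is Schwartz, $\Nc(\alpha)/|\log\alpha|\to\infty$ as $\alpha\to0$. If $\nin(k)\lesssim e^{-|k|^\kappa}$ for some $\kappa>0$, then $\Nc(\alpha)=|\log\alpha|^8$ for small $\alpha$.

\begin{thm}\label{main1}
Let $d\geq3$ and let $\nin\geq0$ be Schwartz. There exist $c=c(d)>0$ and $\delta=\delta(d,\nin)>0$ such that the following holds for all sufficiently small $\alpha$ and all $L$ with
\[
\alpha^{-40d^2}\leq L\leq e^{c\Nc(\alpha)}.
\]
With probability at least $1-e^{-c\Nc(\alpha)}$, the problem \eqref{nls}--\eqref{data} has a smooth solution up to time $T=\delta\Tk$. Moreover
\begin{equation}\label{limit1}
\sup_{t\in[0,T]}\sup_{k\in\Zb_L^d}\Big|\Eb|\widehat u(t,k)|^2-n\Big(\frac t{\Tk},k\Big)\Big|\leq\alpha^c,
\end{equation}
where the expectation is restricted to the event that the smooth solution exists.
\end{thm}

The second theorem has no upper bound on $L$. For an integer $s$, let $G$ be the event that \eqref{nls}--\eqref{data} has a smooth solution on $[0,T]$ with
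\begin{equation}\label{defG}
\|\partial_x^\beta u\|_{L^\infty([0,T]\times\Tb_L^d)}\leq\alpha^{-7d-4|\beta|}\qquad\text{for all }|\beta|\leq s.
\end{equation}

\begin{thm}\label{main2}
Let $d,\nin,c,\delta,T$ be as in Theorem \ref{main1}. Fix $A>0$ and an integer $s\geq s_0(d)$. For all sufficiently small $\alpha$ and \emph{every} $L\geq\alpha^{-40d^2}$, we have
\begin{equation}\label{cost}
\Pb(G)\geq\exp(-\alpha^AL^d)
\end{equation}
and
\begin{equation}\label{limit2}
\sup_{t\in[0,T]}\ \sup_{x\in[-L/2,L/2]^d}\bigg|\Eb\big[u(t,x)\overline{u(t,0)}\,\big|\,G\big]-\int_{\Rb^d}n\Big(\frac t{\Tk},k\Big)e^{2\pi ik\cdot x}\dd k\bigg|\leq\alpha^c.
\end{equation}
\end{thm}

Let $\uin^\infty$ be the homogeneous complex Gaussian field on $\Rb^d$ with spectral density $\nin$.

\begin{cor}\label{main3}
Fix a small $\alpha$ as in Theorem \ref{main2}, and let $L\to\infty$. The laws of $u$ conditioned on $G$ are tight for locally uniform convergence. Every limit is the law of a translation invariant random classical solution of the Schr\"odinger equation in \eqref{nls} on $[0,T]\times\Rb^d$. This solution obeys the bounds \eqref{defG}, and its covariance obeys \eqref{limit2} for all $x\in\Rb^d$. It can be coupled with $\uin^\infty$ so that $\Eb|u(0,x)-\uin^\infty(x)|^2\leq\alpha^A$ for all $x$.
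\end{cor}

We add some comments on these statements.
\begin{itemize}
\item The hypotheses on $d$ and $\nin$ are those of \cite[Theorem 1.1]{DH23}. For a Gaussian or compactly supported spectrum, Theorem \ref{main1} allows $\alpha$ to be as large as $\exp(-C(\log L)^{1/8})$.
\item The event $G$ is a quantitative form of the condition that the solution stays smooth. It does not refer to the kinetic equation or to any expansion.
\item For fixed $\alpha$ and $\nin\neq0$ one has $\Pb(G)\to0$ as $L\to\infty$, because $\uin^\infty$ is unbounded. The content of \eqref{cost} is that the cost per unit volume is $O(\alpha^\infty)$. As Corollary \ref{main3} shows, the conditioning then changes the data by $O(\alpha^\infty)$ in mean square.
\item We do not remove the conditioning when $L>e^{c\Nc(\alpha)}$, and we do not reach the full lifespan of \eqref{wke}. See Section \ref{future}.
\end{itemize}

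\subsection{Background and literature}
For \eqref{nls} out of equilibrium, the kinetic description was first justified on time scales shorter than $\Tk$ by Buckmaster--Germain--Hani--Shatah \cite{BGHS21}, Collot--Germain \cite{CG25} and Deng--Hani \cite{DH19}. Deng and Hani then reached a small multiple of $\Tk$ for $\gamma$ equal or close to $1$ \cite{DH21}, and for all $\gamma\in(0,1)$ \cite{DH23}. In \cite{DH23b} they extended the derivation to the whole lifespan of \eqref{wke}; see \cite{Ken26} for a recent account. In these theorems $\gamma>0$ is fixed, and the error is a power of $L$ that depends on $\gamma$. A diagonal argument gives sequences along which $\gamma\to0$, but it gives no explicit range of $L$ and no uniformity in $L$.

The order of limits $L\to\infty$, then $\alpha\to0$, was treated by Lukkarinen and Spohn \cite{LS11} for time correlations of the lattice equation in thermal equilibrium. Dymov and Kuksin \cite{DK21} treated it for truncated expansions of a damped and driven equation. We know of no earlier derivation at $\gamma=0$ for the continuum equation.

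In \cite[Section 1.3.3]{DH23} it is suggested that this endpoint may be incompatible with the continuum, since the limiting data do not decay and the speed of propagation is infinite. The Cauchy problem with such data is indeed poorly understood. Modulation spaces give local solutions for smooth bounded data \cite{BO09}, but here they only reach times of order $1/\alpha$. Longer times are accessible on the lattice and for regularized nonlinearities \cite{DSS20,Vuo23}, and for Gibbs data in one dimension \cite{Bou00}. Corollary \ref{main3} gives solutions up to time $\delta/(2\alpha^2)$ for data close to $\uin^\infty$.

\subsection{Ingredients of the proof}
We estimate no Feynman diagrams. We quote two results of Deng and Hani: a second moment bound for Picard iterates at one small value of $\gamma$, and their main theorem, which identifies the limit. The scheme of a high order expansion followed by a parametrix for the linearized equation is also theirs. The task is to remove every loss that depends on $L$.

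\emph{Moments in arbitrary volume.} After a frequency truncation, a Picard iterate depends essentially only on the data in a ball whose radius is a power of $T$. Its second moment is a polynomial in the covariance of the data on that ball. By the uniform boundedness principle, the bound of Deng and Hani extends to signed spectra, and so it applies on every larger torus. Adding a small independent noise, we deduce from the same bound an estimate for the derivatives of the iterates with respect to the data.

\emph{The linearized flow on $\Rb^d$.} Since the flow is symplectic, these derivatives give a parametrix between any two times, at low frequencies. High frequencies are controlled by the linearized energy. This step needs a bound on the amplitude of the approximate solution that is much better than the probabilistic one. We get it from local mass conservation, in the spirit of \cite{DSS20}. The resulting $L^2$ bound extends by commutation and duality to an algebra of bounded functions.

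\emph{The conditioning.} We prove \eqref{cost} with the Lov\'asz local lemma, after decomposing the data into fields of finite range. By Talagrand's transport inequality, \eqref{cost} implies that the conditioned data are locally close to Gaussian data. A local stability estimate then gives \eqref{limit2}.

\subsection{Remaining problems}\label{future}
The statement one would like is \eqref{limit1} for all large $L$, without conditioning, on the full lifespan of \eqref{wke}. On a sufficiently large torus, there are rare regions where the data are outside the perturbative regime. To remove the conditioning, one would have to show that these regions do not destabilize their surroundings by emitting fast waves. We do not know how to do this, even for $d=3$. The exponent $8$ in $\Nc(\alpha)$ comes only from the number of iterates controlled in \cite{DH23}. The restriction to small $\delta$ comes from expanding at time zero.

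\section{Preparations}
\subsection{The quoted estimates}
Let $\Sc_+$ be the cone of nonnegative Schwartz functions.

\begin{thm}[\cite{DH23}]\label{thmA}
Let $d\geq3$, $\gamma\in(0,1)$ and $\phi\in\Sc_+$. Take data \eqref{data} on $\Tb_\ell^d$ with spectrum $\phi$. Let $\sum_n\alpha^nv_n$ be the Taylor series in $\alpha$ of the solution to
\[
(i\partial_t-\Delta)v+\alpha\Big(|v|^2-2\fint|v|^2\Big)v=0 .
\]
There is an integer $j=j(d,\gamma,\phi)$ such that $\Eb|v_n(t,x)|^2\leq j^{n+1}\ell^{2\gamma n}$ whenever
\begin{equation}\label{range}
\ell\geq j,\qquad 0\leq t\leq\ell^{2\gamma}/j,\qquad n\leq\tfrac12(\log\ell)^8 .
\end{equation}
\end{thm}

This is \cite[Proposition 2.4]{DH23}, combined with the correlation formula in Section 2.4.3 there and summed over $k$. In the notation of that paper, with box size $\ell$, one has $|(\mathcal J_n)_k(t)|=\ell^{-\gamma n}|\widehat{v_n}(\delta\Tk t,k)|$.

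\begin{thm}[{\cite[Theorem 1.1]{DH23b}}]\label{thmB}
Let $d\geq3$, $\gamma\in(0,1)$, $\alpha=L^{-\gamma}$, and let $\delta$ be smaller than the lifespan of \eqref{wke}. For large $L$, the problem \eqref{nls}--\eqref{data} has a smooth solution up to time $\delta\Tk$ with probability at least $1-e^{-(\log L)^{40d}}$. The left side of \eqref{limit1} is at most $L^{-\theta}$, where $\theta=\theta(d,\gamma)>0$.
\end{thm}

We also use that, for small $\delta$ and $0\leq\tau\leq\delta$,
\begin{equation}\label{wkereg}
|n(\tau,k)|+|\nabla_kn(\tau,k)|\lesssim\langle k\rangle^{-20d},\qquad\int n(\tau,k)\dd k=\int\nin(k)\dd k .
\end{equation}
The bound follows by summing the Taylor series, see \cite[Propositions 6.1 and 6.2]{DH23}. The identity is conservation of mass. The standard facts (A1)--(A5) used below are stated in Appendix \ref{aux}.

\subsection{Parameters and notation}
Throughout,
\[
T=\delta\Tk,\quad N=\lfloor(\log T)^8\rfloor,\quad\Lambda=T^{7d},\quad R=T^{9d},\quad\omega(x)=T(|x|/R)^{1/2}.
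\]
Constants $C,C_0,C_1$ depend only on $d$, and $C_s$ depends only on $d$ and $s$. Constants implicit in $\lesssim$ may depend on all fixed quantities, but not on $\alpha$ or $L$. We take $\alpha$ small depending on all fixed quantities; in particular $\alpha^{-1}\leq T\leq\alpha^{-2}$. We use freely that $T^{CN}e^{-T/8}\leq1$. The notation $O(T^{-\infty})$ means $\lesssim T^{-K}$ for every $K$. Functions on tori are viewed as periodic functions on $\Rb^d$, and $\|\cdot\|_p$ applied to a random variable is its norm in $L^p(\Pb)$.

Fix a radial cutoff $0\leq\chi\leq1$ of Gevrey class $2$, equal to $1$ for $|k|\leq1$ and to $0$ for $|k|\geq2$. Let $P_\lambda$ be the Fourier multiplier $\chi(k/\lambda)$, with kernel $p_\lambda$. A function is \emph{$\lambda$-band-limited} if its Fourier transform is supported in $|k|\leq\lambda$. Let $U(t)=e^{-it\Delta}$.

For $|t|\leq T$ and $1\leq\lambda\leq T\Lambda$, the derivatives of order $\beta$ of $e^{2\pi it|k|^2}\chi(k/\lambda)$ are bounded by $C^{|\beta|+1}(\lambda T)^{|\beta|}(\beta!)^2$. Integration by parts shows that the kernel of $U(t)P_\lambda$ is bounded by
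\begin{equation}\label{kernel}
C\lambda^d\exp\big(-C^{-1}(|x|/\lambda T)^{1/2}\big)\leq T^Ce^{-3\omega(x)} .
\end{equation}
The same bound holds for $\Delta p_\lambda$. The function $\omega$ is subadditive, $\omega(x)\geq T$ for $|x|\geq R$, and $\int e^{-\omega/2}\leq T^C$. We set
\[
W(x)=\mathbf 1_{|x|\leq3R}+e^{-T/4}e^{-\omega(x)} .
\]

\subsection{The ansatz}
Let $m\in[0,T]$ be a constant. If $u$ solves \eqref{nls}, then $w=e^{-2i\alpha mt}u$ solves
\begin{equation}\label{weq}
\partial_tw=-i\Delta w+i\alpha(|w|^2-2m)w .
\end{equation}
Given $f$, define $J_0=U(t)f$ and
\begin{equation}\label{picard}
J_{n+1}(t)=i\alpha\int_0^tU(t-t')\Big(\sum_{n_1+n_2+n_3=n}J_{n_1}\overline{J_{n_2}}J_{n_3}-2mJ_n\Big)(t')\dd t' .
\end{equation}
Our approximate solution is $V=\sum_{n\leq N}J_n$. We always take $n\leq N$ and times in $[0,T]$. If $f$ is $\lambda$-band-limited, then $J_n$ is $(2n+1)\lambda$-band-limited. For $\lambda\leq32\Lambda$ we may therefore replace $U$ by $UP_{T\Lambda}$, and $J_n$ makes sense for $f$ of polynomial growth.

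\begin{lem}\label{rep}
There are kernels $\kappa_{n,j}$, independent of $f$ and $m$, such that for every $32\Lambda$-band-limited $f$ of polynomial growth,
\[
J_n(t,x)=\sum_{j=0}^nm^{n-j}\int\kappa_{n,j}(t,y)\,f(x-y_1)\overline{f(x-y_2)}\cdots f(x-y_{2j+1})\dd y,
\]
and $\sum_j\int|\kappa_{n,j}(t,y)|\exp\big(2\max_i\omega(y_i)\big)\dd y\leq T^{CN}$.
\end{lem}

\begin{proof}
The formula follows from \eqref{picard} by induction. Let $a_n$ be the supremum in $t$ of the weighted norm. By \eqref{kernel} and subadditivity of $\omega$, we have $a_0\leq T^C$ and
\[
a_{n+1}\leq T^C\Big(\sum_{n_1+n_2+n_3=n}a_{n_1}a_{n_2}a_{n_3}+2a_n\Big).
\]
The sum has at most $(N+1)^2\leq T$ terms. Hence $a_n\leq T^{C(3n+1)}$, with a larger $C$.
\end{proof}

Let $\Phi_n(t)h$ be the derivative of $J_n(t)$ with respect to $f$ in the direction $h$, with $m$ fixed. It is $\Rb$-linear in $h$. Let $K_n(t,x,y)$ be the kernel of $\Phi_n(t)P_{4\Lambda}$. This is the $\Rb$-linear map that sends $z\in\mathbb C$ to the value of $\Phi_n(t)[zp_{4\Lambda}(\cdot-y)]$ at $x$. Lemma \ref{rep} and \eqref{kernel} give the crude bounds
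\begin{equation}\label{crude}
|J_n(t,x)|\leq T^{CN},\qquad|K_n(t,x,y)|\leq T^{CN}e^{-2\omega(x-y)}\qquad\text{if }|f|\leq T.
\end{equation}
We measure the true size of the expansion near $y$ by
\[
Z_f(y)=\sum_{n\leq N}4^n\sup\big\{|J_n(t,x)|+|K_n(t,x,x')|:\ t\in[0,T],\ x,x'\in B(y,4R)\big\}.
\]

\begin{lem}\label{local}
Suppose that $|g(x)|\leq T\langle x-y\rangle$ for all $x$, and let $E\supset B(y,6R)$ be measurable. Put $f=P_Tg$ and $\widetilde f=P_T(\mathbf 1_Eg)$. For $x,x'\in B(y,4R)$, the values of $J_n(t,x)$ and $K_n(t,x,x')$ for $f$ and for $\widetilde f$, with the same $m$, differ by at most $e^{-T/2}$. In particular $|Z_f(y)-Z_{\widetilde f}(y)|\leq1$.
\end{lem}

\begin{proof}
By \eqref{kernel}, both functions are bounded by $T^C\langle\cdot-y\rangle$, and $|f-\widetilde f|\leq T^Ce^{-T}$ on $B(y,5R)$. In Lemma \ref{rep}, the region $\max_i|y_i|\leq R$ therefore contributes at most $T^{CN}e^{-T}$ to the difference. The complementary region obeys the same bound, because there $\max_i\omega(y_i)\geq T$, while $\langle z\rangle^{2N+1}e^{-\omega(z)}\leq T^{CN}$ for all $z$. For $K_n$, one factor is replaced by a bounded translate of $p_{4\Lambda}$.
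\end{proof}

\subsection{The main estimates}
We call $f$ \emph{admissible} if it is a centered, translation invariant, circularly symmetric Gaussian field on $\Rb^d$ whose covariance $\cv(x)=\Eb f(x)\overline{f(0)}$ is $16\Lambda$-band-limited. Periodic fields are allowed. For admissible $f$ we always take $m=\cv(0)$, and we put
\[
\Gamma_{n,n'}[\cv](t,x)=\Eb\,J_n(t,x)\overline{J_{n'}(t,0)}.
\]

\begin{prop}\label{cov}
There are integers $q,j_0$, depending only on $d$, with the following property. Put
\[
\ell=(j_0T)^{20d},\qquad\|\cv\|_*=\sup_{|x|\leq\ell}\ \max_{|\beta|\leq q}\ \langle x\rangle^q|\partial^\beta\cv(x)| .
\]
Fix $M\geq1$. If $\cv,\cv'$ are covariances of admissible fields with $\|\cv\|_*,\|\cv'\|_*\leq M$, then for $|x|\leq TR$,
\begin{align*}
|\Gamma_{n,n'}[\cv](t,x)|&\leq CM(CM\sqrt\delta)^{n+n'},\\
|\Gamma_{n,n'}[\cv](t,x)-\Gamma_{n,n'}[\cv'](t,x)|&\leq CM(CM\sqrt\delta)^{n+n'}\big(\|\cv-\cv'\|_*+e^{-T/4}\big).
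\end{align*}
\end{prop}

\begin{prop}\label{mom}
Let $f$ be admissible and $2T$-band-limited, with $\|\cv\|_*\leq M$. Let $p=26d$. If $\delta$ is small depending on $(d,M)$, then for all $x,y$,
\[
\|J_n(t,x)\|_p\lesssim8^{-n},\qquad\|K_n(t,x,y)\|_p\leq8^{-n}T^{C_0}W(x-y),\qquad\|Z_f(y)\|_p\leq T^{C_0}.
\]
\end{prop}

The other two estimates are deterministic. In both we assume, for a large constant $C_1$, that
\begin{equation}\label{standing}
f\text{ is $2T$-band-limited},\qquad|f|\leq T,\qquad0\leq m\leq T,\qquad T^{C_1}\leq\Theta\leq2^{N/12}.
\end{equation}
A point $y$ is called \emph{good} if
\[
|J_n(t,x)|+|K_n(t,x,x')|\leq4^{-n}\Theta\qquad\text{for all }n\leq N,\ t\in[0,T],\ x,x'\in B(y,3R).
\]
If $Z_f(y_0)\leq\Theta$, then every point of $B(y_0,R)$ is good.

\begin{prop}\label{exist}
Assume \eqref{standing}, and that all points of $\Rb^d$ are good. Let $s\geq4d$, and suppose that $T^{C_s}\leq\Theta\leq2^{N/C_s}$ and $\|\uin-f\|_{W^{s+2d,\infty}}\leq\Theta^{-C_s}$. Then \eqref{weq} has a solution on $[0,T]\times\Rb^d$ with data $\uin$, and
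\[
\sup_t\|w(t)-V(t)\|_{W^{s,\infty}}\leq\Theta^{-1},\qquad|\partial^\beta V|\leq C_sT^{3d+2|\beta|}\quad(|\beta|\leq s).
\]
If $f$ and $\uin$ are smooth and $L$-periodic, then so is $w$.
\end{prop}

\begin{prop}\label{stab}
Assume \eqref{standing}, and that all points of $B(0,\Theta^{12})$ are good. Let $w$ solve \eqref{weq} on $[0,T]\times\Rb^d$, with $|\partial^\beta w|\leq T^{7d+4|\beta|}$ for $|\beta|\leq s$, where $T^s\geq\Theta^{12}$. If $|w(0)-f|\leq\Theta^{-12}$ on $B(0,\Theta^{12})$, then $|w(t,0)-V(t,0)|\leq\Theta^{-1}$ for all $t\in[0,T]$.
\end{prop}

Propositions \ref{cov} and \ref{mom} are proved in Section \ref{secmom}, and Propositions \ref{exist} and \ref{stab} in Section \ref{seclin}. The main theorems are proved in Sections \ref{sec1} and \ref{sec2}.

\section{Moment estimates in arbitrary volume}\label{secmom}
\subsection{Proof of Proposition \ref{cov}}
Fix $\gamma=1/(40d)$. In the first two steps $\ell$ is a free parameter.

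\smallskip
\underline{\emph{Step 1: A deterministic gauge.}}
Take data on $\Tb_\ell^d$ with spectrum $\phi\in\Sc_+$. Let $\mu=\fint|\uin|^2$ and $m=\Eb\mu=\ell^{-d}\sum_k\phi(k)$. Let $\sum_n\alpha^nw_n$ be the Taylor series of the solution to \eqref{weq}, and put
\[
Q(\phi)=\Eb\,w_n(t,x)\overline{w_{n'}(t,0)},\qquad D=n+n'+1 .
\]
By Wick's formula, $Q$ is a homogeneous polynomial of degree $D$ in $\phi|_{\Zb_\ell^d}$, and it is continuous on $\ell^1(\Zb_\ell^d)$. So it is defined and continuous on all real Schwartz functions.

Conservation of mass gives $w=e^{2i\alpha(\mu-m)t}v$, with $v$ as in Theorem \ref{thmA}. Hence
\[
w_n=\sum_{a=0}^n\frac{(2i(\mu-m)t)^a}{a!}\,v_{n-a}.
\]
We have $\|\mu-m\|_2\leq C_\phi\ell^{-d/2}$. By (A1), $\|(\mu-m)^a\|_4\leq(4aC_\phi\ell^{-d/2})^a$ and $\|v_n\|_4\leq3^{n+1}\|v_n\|_2$. For $t\leq\ell^{2\gamma}$ and large $\ell$, each coefficient of $v_{n-a}$ above thus has $L^4$ norm at most $1$. By Theorem \ref{thmA} and Cauchy--Schwarz, for every $\phi\in\Sc_+$ there is an integer $j$ such that
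\begin{equation}\label{Fj}
|Q(\phi)|\leq j^D\ell^{\gamma(D-1)}
\end{equation}
for all $x$ and all $\ell,t,n,n'$ in the range \eqref{range}.

\smallskip
\underline{\emph{Step 2: Uniformity and signed spectra.}}
For each $j$, the set of $\phi\in\Sc_+$ that satisfy \eqref{Fj} throughout this range is closed. These sets cover the complete metric space $\Sc_+$. By Baire's theorem, one of them has nonempty interior. So there are $j_0$, $\phi_0\in\Sc_+$, $r>0$ and $q_0>d$ such that \eqref{Fj} holds with $j=j_0$ for $\phi=\phi_0+\psi$, whenever $\psi\in\Sc_+$ and
\[
\|\psi\|:=\max_{|\beta|\leq q_0}\sup_k\ \langle k\rangle^{q_0}|\partial^\beta\psi(k)|\leq r .
\]
These choices depend only on $d$. The symmetric $D$-linear form $\widetilde Q$ associated with $Q$ satisfies
\[
D!\,\widetilde Q(\psi_1,\dots,\psi_D)=\sum_{\epsilon\in\{0,1\}^D}(-1)^{D-|\epsilon|}\,Q\Big(\phi_0+\sum_i\epsilon_i\psi_i\Big).
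\]
We apply this with $\psi_i\in\Sc_+$ of norm $r/D$, and use $D^D/D!\leq e^D$. By homogeneity we obtain, for all $\psi_i\in\Sc_+$,
\begin{equation}\label{multi}
|\widetilde Q(\psi_1,\dots,\psi_D)|\leq C^D\ell^{\gamma(D-1)}\prod_i\|\psi_i\| .
\end{equation}
A real $\psi\in C_c^\infty$ is the difference of $\psi+\psi'$ and $\psi'=\|\psi\|\langle k\rangle^{-q_0}\chi(k/\lambda)$. For large $\lambda$ both lie in $\Sc_+$ and have norm at most $C\|\psi\|$. Therefore \eqref{multi} holds for all real $\psi_i\in C_c^\infty$.

\smallskip
\underline{\emph{Step 3: Comparison with the torus $\Tb_\ell^d$.}}
Now let $\ell=(j_0T)^{20d}$, so that $\ell^{2\gamma}=j_0T$. Then \eqref{range} holds with $j=j_0$ for $t\leq T$ and $n\leq N$, and $\alpha\ell^\gamma\leq C\sqrt\delta$. Put $q=q_0+d+1$. Given $\cv$, define
\[
\phi_\cv(k)=\chi\Big(\frac k{16\Lambda}\Big)\int\cv(x)\chi\Big(\frac{8x}\ell\Big)e^{-2\pi ik\cdot x}\dd x,\qquad
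\cv^\flat(x)=\ell^{-d}\sum_{k\in\Zb_\ell^d}\phi_\cv(k)e^{2\pi ik\cdot x}.
\]
The function $\phi_\cv$ is real, since $\cv(-x)=\overline{\cv(x)}$, but it need not be nonnegative. It is linear in $\cv$, and $\|\phi_\cv\|\leq C\|\cv\|_*$. Both $\cv$ and $\cv^\flat$ are bounded by $CM$ on $\Rb^d$.

By Poisson summation, $\cv^\flat$ is the $\ell$-periodization of $P_{16\Lambda}\big(\cv\,\chi(8\cdot/\ell)\big)$. Since $P_{16\Lambda}\cv=\cv$, the bound \eqref{kernel} gives
\begin{equation}\label{flat}
|\cv^\flat(x)-\cv(x)|\leq T^Ce^{-T}\qquad\text{for }|x|\leq\ell/16 .
\end{equation}

Lemma \ref{rep} and Wick's formula write $\Gamma_{n,n'}[\cv](t,x)$ as a sum of integrals of $\kappa_{n,j}(t,y)\overline{\kappa_{n',j'}(t,y')}$. The integrands are sums of at most $(2N+1)!$ products of $D$ values of $\cv$, where $m=\cv(0)$ counts as such a value. The same expression with $\cv^\flat$ in place of $\cv$ equals $\alpha^{n+n'}Q(\phi_\cv)$. Indeed, this is an identity between two polynomials in the finitely many numbers $\phi_\cv(k)$ with $k\in\Zb_\ell^d$, $|k|\leq32\Lambda$, and it holds whenever these numbers are nonnegative.

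In either expression, the region where some $|y_i|$ or $|y_i'|$ exceeds $R$ contributes at most $T^{CN}e^{-T}$. Elsewhere all arguments of the covariance have length at most $TR+2R\leq\ell/16$, and \eqref{flat} applies. Thus
\[
\big|\Gamma_{n,n'}[\cv](t,x)-\alpha^{n+n'}Q(\phi_\cv)\big|\leq e^{-T/2}.
\]
Both assertions now follow from \eqref{multi}, because $e^{-T/4}\leq\delta^N$. \qed

\subsection{Proof of Proposition \ref{mom}}
Proposition \ref{cov} gives $\|J_n(t,x)\|_2\lesssim(CM\sqrt\delta)^n$. By (A1) the same holds in $L^{3p}$, with a larger $C$.

To estimate $K_n$, let $f'$ be an admissible field, independent of $f$, with spectral density $\chi(k/8\Lambda)$. Its covariance is $p_{8\Lambda}$, and $\|p_{8\Lambda}\|_*\leq C\Lambda^{d+q}$. Let $\theta_0=\Lambda^{-d-q}$. For $0\leq\theta\leq\theta_0$, Proposition \ref{cov} applies to $f+\sqrt\theta f'$ with $M+C$ in place of $M$.

Let $h=zp_{4\Lambda}(\cdot-y)$ with $|z|=1$. The spectral density of $f'$ equals $1$ on the Fourier support of $h$. So $h$ is a Cameron--Martin direction of $\sqrt\theta f'$, of norm at most $C\theta^{-1/2}\Lambda^{d/2}$. Let $\pi(\theta)$ be the second moment of $\Phi_n(t)h$ at $x$, for the field $f+\sqrt\theta f'$. By (A1),
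\[
\pi(\theta)\leq T^C(CM\sqrt\delta)^{2n}\qquad\text{for }\theta_0/2\leq\theta\leq\theta_0 .
\]
Wick's formula shows that $\pi$ is a polynomial in $\theta$ of degree at most $2n$; note that $m$ is affine in $\theta$. By Chebyshev's extremal inequality for polynomials, $|\pi(0)|\leq6^{2n}\sup_{[\theta_0/2,\theta_0]}|\pi|$. Together with (A1), this gives
\[
\|K_n(t,x,y)\|_{3p}\leq T^C(CM\sqrt\delta)^n .
\]
The bounds \eqref{crude} also hold in $L^p(\Pb)$, by H\"older's inequality and $\|f(x)\|_{2Np+p}\leq T$. Using them for $|x-y|>3R$, and taking $\delta$ small, we obtain the first two estimates.

Both $J_n$ and $K_n$ are $T\Lambda$-band-limited in each space variable. A space derivative is therefore a convolution with a kernel of $L^1$ norm at most $T^C$. The time derivatives are given by \eqref{picard} and its linearization, and are estimated by H\"older's inequality and the $L^{3p}$ bounds. So every mixed derivative of $J_n$ or $K_n$, of order at most one in each scalar variable, has $L^p$ norm at most $8^{-n}T^C$. The supremum in the definition of $Z_f(y)$ is bounded by the integrals of these derivatives over a box of volume $T^C$. Summing over $n$ gives the last estimate. \qed

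\section{Linearization and stability}\label{seclin}
In this section we assume \eqref{standing} and write $P=P_\Lambda$. The constant $C_1$ is so large that $\Theta$ dominates each of the factors $T^C$ below. The function $V$ is $T^2$-band-limited, so $PV=V$.

\subsection{The parametrix}
By \eqref{picard}, $V$ solves \eqref{weq} with the error
\[
\mathfrak e:=\partial_tV+i\Delta V-i\alpha(|V|^2-2m)V=-i\alpha\Big(\sum_{\substack{n_1,n_2,n_3\leq N\\n_1+n_2+n_3\geq N}}J_{n_1}\overline{J_{n_2}}J_{n_3}-2mJ_N\Big).
\]
If $y$ is good, then
\begin{equation}\label{err}
|V|\leq2\Theta,\qquad|\mathfrak e|\leq2^{-N}\qquad\text{on }[0,T]\times B(y,3R).
\end{equation}
The function $w=V+b$ solves \eqref{weq} if and only if
\begin{equation}\label{beq}
\partial_tb=\Lc b+\Qc(b)-\mathfrak e,
\end{equation}
where
\[
\Lc b=-i\Delta b+i\alpha\big(2(|V|^2-m)b+V^2\overline b\big),\qquad\Qc(b)=i\alpha\big(2V|b|^2+\overline Vb^2+|b|^2b\big).
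\]
We decompose $\Lc=\sum_{j=0}^{2N+1}\Lc_j$, where $\Lc_0=-i\Delta$ and, for $j\geq1$,
\[
\Lc_jb=i\alpha\sum_{\substack{n_1,n_2\leq N\\n_1+n_2=j-1}}\big(2J_{n_1}\overline{J_{n_2}}\,b+J_{n_1}J_{n_2}\overline b\big)-2i\alpha m\mathbf 1_{j=1}b .
\]
Differentiating \eqref{picard} gives $\partial_t\Phi_n=\sum_{j=0}^n\Lc_j\Phi_{n-j}$, with $\Phi_0=U$ and $\Phi_n(0)=0$ for $n\geq1$. Each $\Phi_n(t)$ is bounded on $L^2(\Rb^d)$.

Let $\sigma(a,b)=\operatorname{Im}\int a\overline b$. For an $\Rb$-linear operator $\mathcal A$, define $\mathcal A^\dagger$ by $\sigma(\mathcal Aa,b)=\sigma(a,\mathcal A^\dagger b)$. This is the real adjoint conjugated by $i$. It has the same norm as $\mathcal A$, and its kernel at $(x,y)$ has the same norm as the kernel of $\mathcal A$ at $(y,x)$. We have $P_\lambda^\dagger=P_\lambda$. We also have $\Lc_j^\dagger=-\Lc_j$, because the sum of the $J_{n_1}\overline{J_{n_2}}$ is real.

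It follows that $\sum_{a+a'=n}\Phi_a^\dagger\Phi_{a'}$ is constant in time, so it equals $\mathbf 1_{n=0}$. In other words, $\sum z^n\Phi_n^\dagger$ is a left inverse of $\sum z^n\Phi_n$ modulo $z^{N+1}$. Since $\Phi_0$ is invertible, it is also a right inverse. For $t,t'\in[0,T]$, in either order, define
\[
X(t,t')=\sum_{a+a'\leq N}\Phi_a(t)\Phi_{a'}(t')^\dagger .
\]
Then $X(t',t')=1$, and
\begin{equation}\label{defE}
E(t,t'):=(\partial_t-\Lc(t))X(t,t')=-\sum_{\substack{a+a'\leq N\\j+a+a'>N}}\Lc_j(t)\Phi_a(t)\Phi_{a'}(t')^\dagger .
\end{equation}

\begin{lem}\label{param}
If $y$ is good, then the kernels of $X(t,t')P$ and $E(t,t')P$ at $(x,y)$ are bounded by $\Theta^3W(x-y)$ and $2^{-N}W(x-y)$, respectively.
\end{lem}

\begin{proof}
The operator $\Phi_{a'}^\dagger$ changes the length of a frequency by at most $4NT$. Hence the range of $\Phi_{a'}^\dagger P$ is $4\Lambda$-band-limited, and
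\[
\Phi_a(t)\Phi_{a'}(t')^\dagger P=\big(\Phi_a(t)P_{4\Lambda}\big)\big(\Phi_{a'}(t')P_{4\Lambda}\big)^\dagger P .
\]
The kernel of this operator at $(x,y)$ is bounded by
\[
\iint|K_a(t,x,x')|\,|K_{a'}(t',y',x')|\,|p_\Lambda(y'-y)|\dd x'\dd y' .
\]
Consider first the region where $|x-x'|$, $|x'-y'|$ and $|y'-y|$ are all at most $R$. There all the points lie in $B(y,3R)$, so this region contributes at most $4^{-a-a'}T^C\Theta^2\mathbf 1_{|x-y|\leq3R}$. By \eqref{crude} and subadditivity of $\omega$, the rest contributes at most $T^{CN}e^{-T/2}e^{-\omega(x-y)}$. Summing over $a,a'$ gives the first bound.

In \eqref{defE} only indices $j\geq1$ occur. The coefficients of $\Lc_j$ are bounded by $CN4^{-j}\Theta^2$ on $B(y,3R)$ and by $T^{CN}$ everywhere. Since $j+a+a'>N$, the first region contributes at most $4^{-N}T^C\Theta^4\leq2^{-N}$. The rest is treated as before.
\end{proof}

\subsection{The linearized flow on $L^2$}
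Let $S(t,t')$ be the propagator of $\partial_tb=\Lc b$. The coefficients are smooth and bounded, so $S$ is bounded on every $H^k(\Rb^d)$ and preserves the Schwartz class. Moreover $S(t,t')^\dagger=S(t',t)$.

\begin{lem}\label{L2}
If all points are good, then $|V|\leq T^{3d}$, and $\|S(t,t')\|_{L^2\to L^2}\leq\Theta^6$ for all $t,t'\in[0,T]$.
\end{lem}

\begin{proof}
\underline{\emph{Step 1: The amplitude.}}
Fix $y$, and let $\varpi(x)=\langle(x-y)/T^3\rangle^{-d-1}$ and $I(t)=\int\varpi|V|^2$. Since $V=p_{T^2}*V$ and $\varpi(x)\leq C\langle x-x'\rangle^{d+1}\varpi(x')$, we have
\[
\int\varpi|\nabla V|^2\leq CT^4I,\qquad|V(t,y)|^2\leq CT^{2d}I .
\]
The nonlinear term does not contribute to $\partial_t|V|^2$. Using $|\nabla\varpi|\leq CT^{-3}\varpi$ and $|\mathfrak e|\leq1$, we find
\[
I'\leq CT^{-3}\int\varpi|V||\nabla V|+2\int\varpi|V||\mathfrak e|\leq CT^{-1}I+CT^{3d+1}.
\]
Also $I(0)\leq CT^{3d+2}$. Gronwall's inequality gives $I\leq CT^{3d+2}$ on $[0,T]$. Hence $|V|^2\leq CT^{5d+2}\leq T^{6d}$. Bernstein's inequality and the equation for $V$ then give $|\partial_tV|\leq CT^{9d}$.

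\smallskip
\underline{\emph{Step 2: High frequencies.}}
Let $S_*$ be the supremum over $t,t'$ of $\|S(t,t')\|_{L^2\to L^2}$, which is finite. Let $S_{\mathrm{lo}}$ be the supremum of $\|S(t,t')P\|_{L^2\to L^2}$. By taking adjoints, $S_{\mathrm{lo}}$ is also the supremum of $\|PS(t,t')\|_{L^2\to L^2}$.

Write $\Lc=i\mathcal H$. The operator $\mathcal H$ is symmetric for the real inner product of $L^2$. For $b(t)=S(t,t')b_0$ we therefore have $\frac{\mathrm d}{\mathrm dt}(\mathcal Hb,b)=((\partial_t\mathcal H)b,b)$. By Step 1, this gives
\begin{equation}\label{energy}
\|\nabla b(t)\|_{L^2}^2\leq\|\nabla b_0\|_{L^2}^2+CT^{12d+1}\sup_{[0,T]}\|b\|_{L^2}^2 .
\end{equation}
Since $\|(1-P)b\|_{L^2}\leq T^{-7d}\|\nabla b\|_{L^2}$, it follows that
\[
\sup_{[0,T]}\|b\|_{L^2}\leq S_{\mathrm{lo}}\|b_0\|_{L^2}+\|b_0\|_{H^1}+\tfrac12\sup_{[0,T]}\|b\|_{L^2}.
\]
We absorb the last term and use \eqref{energy} again. This shows that $S(t,t')$ has norm at most $T^{7d}(1+S_{\mathrm{lo}})$ on $H^1$. By duality the same holds on $H^{-1}$, and interpolation gives
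\begin{equation}\label{hi}
S_*\leq CT^{7d}(1+S_{\mathrm{lo}}).
\end{equation}

\underline{\emph{Step 3: Low frequencies.}}
By \eqref{defE},
\[
S(t,t')P=X(t,t')P-\int_{t'}^tS(t,t'')E(t'',t')P\dd t'' .
\]
Lemma \ref{param} and Schur's test yield $S_{\mathrm{lo}}\leq\Theta^4+2^{-N}\Theta S_*$. Inserting this in \eqref{hi} and absorbing the term with $S_*$, we obtain $S_*\leq\Theta^6$.
\end{proof}

\subsection{Proof of Proposition \ref{exist}}
The bounds on $\partial^\beta V$ follow from Lemma \ref{L2} and Bernstein's inequality. For $y\in\Rb^d$ and $r=s+2d$, define
\begin{gather*}
\|\varphi\|_{\Sigma_y}=\sum_{|\beta|+|\beta'|\leq d}\|(x-y)^\beta\partial^{\beta'}\varphi\|_{L^2},\\
\|h\|_Y=\sup_y\sup_{\|\varphi\|_{\Sigma_y}\leq1}|\sigma(h,\varphi)|,\qquad\|h\|_{Y^r}=\max_{|\beta|\leq r}\|\partial^\beta h\|_Y .
\end{gather*}
Since $\langle x\rangle^{-d}\in L^2$, we have $\|h\|_Y\leq C\|h\|_{L^\infty}$. The Leibniz rule gives $\|gh\|_Y\leq C\|g\|_{W^{d,\infty}}\|h\|_Y$. Testing against functions supported in a unit ball shows that $Y^r$ embeds in the uniformly local space $H^{r-d}$. Hence
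\[
C_s^{-1}\|h\|_{W^{s,\infty}}\leq\|h\|_{Y^r}\leq C\|h\|_{W^{r,\infty}} .
\]
In each term of $\partial^\beta(gh)$ with $|\beta|\leq r$, one factor carries at most $r/2$ derivatives. As $r/2+d\leq s$, the Banach space $Y^r$ is an algebra.

We claim that
\begin{equation}\label{SY}
\|S(t,t')\|_{Y^r\to Y^r}\leq\Theta^{C_s}.
\end{equation}
Let $b$ be a Schwartz solution of $\partial_tb=\Lc b$, and put $b_{\beta,\beta'}=(x-y)^\beta\partial^{\beta'}b$. Then $(\partial_t-\Lc)b_{\beta,\beta'}$ is a sum of terms of two kinds:
\begin{itemize}
\item constant multiples of $b_{\beta-e_j,\beta'+e_j}$ and $b_{\beta-2e_j,\beta'}$, where $e_j$ is a coordinate vector;
\item $b_{\beta,\beta''}$ or its conjugate, with $|\beta''|<|\beta'|$, multiplied by a derivative of $|V|^2$ or $V^2$.
\end{itemize}
In each of them $|\beta|+|\beta'|$ has not increased, while $2|\beta|+|\beta'|$ has decreased. By Duhamel's formula, Lemma \ref{L2} and induction on $2|\beta|+|\beta'|$, the norm of $S(t,t')$ on $\Sigma_y$ is at most $\Theta^C$, uniformly in $y$.

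The formula $\sigma(S(t,t')h,\varphi)=\sigma(h,S(t',t)\varphi)$ now extends $S$ to $Y$, with norm at most $\Theta^C$. This extension gives the unique solution in $L^\infty_tY$ of the linear equation, with time integrals understood weakly. Finally, $(\partial_t-\Lc)\partial^\beta b$ is a sum of lower order derivatives of $b$ and $\overline b$, with coefficients of $W^{d,\infty}$ norm at most $T^{C_s}$. Induction on $|\beta|$, justified by difference quotients, proves \eqref{SY}.

We solve \eqref{beq} in the form
\[
b(t)=S(t,0)(\uin-f)+\int_0^tS(t,t')\big(\Qc(b)-\mathfrak e\big)(t')\dd t' .
\]
By \eqref{err} and Bernstein's inequality, $\|\mathfrak e\|_{Y^r}\leq T^{C_s}2^{-N}$. On a ball of radius $\rho\leq1$ in $Y^r$, the map $\Qc$ has Lipschitz constant at most $T^{C_s}\rho$. By \eqref{SY}, there is $a=a(d,s)\geq2$ such that the right side has Lipschitz constant at most $\frac12$ on the ball of radius $\Theta^{-a}$ in $L^\infty([0,T];Y^r)$. It maps this ball to itself when the constant $C_s$ in the statement is large enough. The fixed point satisfies $\|b\|_{W^{s,\infty}}\leq\Theta^{-1}$.

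Periodicity follows from uniqueness of the fixed point. Smoothness on the torus follows from persistence of regularity for bounded solutions. \qed

\subsection{Proof of Proposition \ref{stab}}
Let $b=w-V$, and let $y$ be such that $B(y,3R)\subset B(0,\Theta^{12})$. Fix $t$ and $|z|=1$, and put $\psi(t')=X(t',t)[zp_\Lambda(\cdot-y)]$. Then $\sigma(b(t),\psi(t))=\operatorname{Im}(\overline z\,Pb(t,y))$. By \eqref{beq}, \eqref{defE} and $\Lc^\dagger=-\Lc$,
\[
\frac{\mathrm d}{\mathrm dt'}\sigma(b,\psi)=\sigma\big(\Qc(b)-\mathfrak e,\psi\big)+\sigma\big(b,E(t',t)[zp_\Lambda(\cdot-y)]\big).
\]
We integrate over $[0,t]$ and apply Lemma \ref{param}. On $B(y,3R)$ we have $|b|\leq3\Theta$, $|\Qc(b)|\leq C\Theta|b|^2$ and $|\mathfrak e|\leq2^{-N}$. Outside this ball all three are bounded by $T^{CN}$, which is compensated by the factor $e^{-T/4}$ in $W$.

For the high frequencies, $(1-P)b=(1-P)w$. This is bounded by $C_s\Lambda^{-s}T^{7d+4s}\leq T^{-s}$, since $s\geq12C_1\geq7d$. Each of $|b(0)|$ on $B(y,3R)$, $2^{-N}$ and $T^{-s}$ is at most $\Theta^{-12}$. Altogether,
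\begin{equation}\label{boot}
|b(t,y)|\leq\Theta^5\Big(\Theta^{-12}+\sup_{[0,t]\times B(y,3R)}|b|^2\Big).
\end{equation}
We also have $|\partial_tb|\leq\Theta^4$ at every good point. For $w$ this follows from \eqref{weq}. For $V$ it follows from \eqref{err}, \eqref{crude} and $\Delta V=(\Delta p_{T^2})*V$.

Suppose that $|b|\leq\Theta^{-6}$ on $[0,t]\times B(0,\rho)$, where $\rho\leq\Theta^{12}$. Then $|b|\leq2\Theta^{-6}$ on $[0,t_1]\times B(0,\rho)$, with $t_1=\min(T,t+\Theta^{-10})$. By \eqref{boot}, we recover $|b|\leq\Theta^{-6}$ on $[0,t_1]\times B(0,\rho-3R)$.

We start from $t=0$ and $\rho=\Theta^{12}$, and reach time $T$ in at most $T\Theta^{10}+1$ steps. The radius decreases in total by at most $3R(T\Theta^{10}+1)\leq\Theta^{11}$. Hence $|b(t,0)|\leq\Theta^{-6}$ on $[0,T]$. \qed

\section{Proof of Theorem \ref{main1}}\label{sec1}
Let $L\geq L_0:=\alpha^{-40d^2}$, so that $L\geq T^{20d^2}\geq4\ell$. In this section $f=P_T\uin$. This field is admissible. Its covariance $\cv_L$ is the $L$-periodization of the inverse Fourier transform $\cv_\infty$ of $\chi(k/T)^2\nin(k)$. Since $\cv_\infty$ is bounded in the Schwartz space uniformly in $T$,
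\begin{equation}\label{cL}
\|\cv_L\|_*\leq M,\qquad\|\cv_L-\cv_{L_0}\|_*=O(T^{-\infty}),
\end{equation}
with $M=M(d,\nin)$. We take $M$ large enough to cover also the field in Section \ref{lll}. We then fix $\delta$ so small that Proposition \ref{mom} and \eqref{wkereg} apply, and that $CM\sqrt\delta\leq\frac12$ in Proposition \ref{cov}. The constant $c=c(d)>0$ may decrease from line to line.

\subsection{Comparison with the approximate solution}\label{compare}
Let $\Theta=e^{c_1\Nc(\alpha)}$, where $c_1=c_1(d)$ is small, and suppose that $L\leq\Theta^{1/(20d)}$. This $\Theta$ exceeds every fixed power of $T$, and $\Theta\leq2^{N/C_s}$ for $s=4d$. We check the other hypotheses of Proposition \ref{exist} with this value of $s$.

Cover the torus by $CL^d$ unit balls. By Proposition \ref{mom}, all points are good outside an event of probability $CL^dT^{2C_0}\Theta^{-2}$. By (A2), the probability that $\sup|f|>T$ is at most $CL^de^{-T}$. Next, $\uin-f$ has only frequencies $|k|\geq T\geq1/\alpha$, and there $\nin\leq e^{-\Nc(\alpha)/2}\sqrt{\nin}$. Sobolev's inequality gives
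\[
\Eb\|\uin-f\|_{W^{6d,\infty}}^2\lesssim L^de^{-\Nc(\alpha)/2}.
\]
If $c_1$ is small, Proposition \ref{exist} therefore applies outside an event of probability at most $\Theta^{-1}$. This proves the existence statement of Theorem \ref{main1}.

Outside the exceptional event,
\[
\big||\widehat u(t,k)|^2-|\widehat V(t,k)|^2\big|\leq CL^dT^{3d}\Theta^{-1}.
\]
On the exceptional event we use Cauchy--Schwarz. We have $\|\widehat V(t,k)\|_4\lesssim L^{d/2}$ by Proposition \ref{mom}, and $|\widehat u(t,k)|\leq\|\uin\|_{L^2}$ whenever a smooth solution exists. The same argument applies to the mass. We obtain
\begin{equation}\label{uV}
\Eb|\widehat u(t,k)|^2=\Eb|\widehat V(t,k)|^2+O(\Theta^{-1/4}),\qquad\Eb|V(t,x)|^2=\Eb|\uin(x)|^2+O(\Theta^{-1/4}).
\end{equation}
In particular, \eqref{uV} holds for $L=L_0$.

\subsection{The covariance of the approximate solution}
Put $\Gamma_L(t,x)=\Eb\,V(t,x)\overline{V(t,0)}$ and $\tau=t/\Tk$. The next statement, together with \eqref{uV}, completes the proof of Theorem \ref{main1}.

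\begin{prop}\label{ident}
For every $L\geq L_0$, $t\in[0,T]$, $k\in\Zb_L^d$ and $x\in[-L/2,L/2]^d$,
\[
\big|\Eb|\widehat V(t,k)|^2-n(\tau,k)\big|+\Big|\Gamma_L(t,x)-\int n(\tau,k')e^{2\pi ik'\cdot x}\dd k'\Big|\lesssim\alpha^c .
\]
\end{prop}

\begin{proof}
By Proposition \ref{cov} and \eqref{cL},
\begin{equation}\label{near}
|\Gamma_L|\lesssim1,\qquad\Gamma_L-\Gamma_{L_0}=O(T^{-\infty})\qquad\text{for }|x|\leq TR .
\end{equation}
For larger $x$ we use the covariance identity (A3). We have $\Eb V=0$ by phase invariance. The derivative of $V$ with respect to $f$ has kernel $\sum_nK_n$ on $2T$-band-limited directions. So (A3), Cauchy--Schwarz and Proposition \ref{mom} give
\[
|\Gamma_L(t,x)|\leq T^C\,(W*W*|\cv_L|)(x)\leq T^C\sum_{z\in\Zb^d}(W*W*|\cv_\infty|)(x+Lz).
\]
When $|x|\geq TR$, one of the three arguments in the convolution has length at least $|x|/3>3R$. Hence $(W*W*|\cv_\infty|)(x)=O(T^{-\infty})\langle x\rangle^{-d-1}$ there. It follows that
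\begin{equation}\label{far}
\Gamma_L(t,\cdot)=O(T^{-\infty})\quad\text{in both $L^1$ and $L^\infty$ of }[-L/2,L/2]^d\setminus B(0,TR).
\end{equation}

Define $F(t,k)=\int_{|x|\leq TR}\Gamma_{L_0}(t,x)e^{-2\pi ik\cdot x}\dd x$ for $k\in\Rb^d$. Since $\Eb|\widehat V(t,k)|^2=\int_{\Tb_L^d}\Gamma_Le^{-2\pi ik\cdot x}\dd x$, the bounds \eqref{near} and \eqref{far} give
\[
\Eb|\widehat V(t,k)|^2=F(t,k)+O(T^{-\infty})\qquad(L\geq L_0,\ k\in\Zb_L^d).
\]
We now apply \eqref{uV} and Theorem \ref{thmB} on the torus of size $L_0$, with $\gamma=1/(40d^2)$. They show that $|F(t,k)-n(\tau,k)|\lesssim\alpha^c$ for $k\in\Zb_{L_0}^d$. Moreover $|\nabla_kF|\lesssim(TR)^{d+1}\leq L_0/T$. With \eqref{wkereg}, this extends the bound to all $k\in\Rb^d$, and proves the first estimate.

For the second, let $\nu_k=\Eb|\widehat V(t,k)|^2\geq0$ on the torus of size $L_0$, and write $n_k=n(\tau,k)$. By \eqref{uV} and \eqref{wkereg}, we have $L_0^{-d}\sum_k(\nu_k-n_k)=O(1/L_0)$. By the first estimate, $(n_k-\nu_k)_+\lesssim\min(|n_k|,\alpha^c)$. Therefore
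\[
L_0^{-d}\sum_k|\nu_k-n_k|=L_0^{-d}\sum_k\big(\nu_k-n_k+2(n_k-\nu_k)_+\big)\lesssim\alpha^{c/2}.
\]
Now $\Gamma_{L_0}(t,x)=L_0^{-d}\sum_k\nu_ke^{2\pi ik\cdot x}$. Comparing the Riemann sum with the integral and using \eqref{near}, we obtain the second estimate for $|x|\leq TR$. For $|x|>TR$, both terms are $O(1/T)$, by \eqref{far} and \eqref{wkereg}.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec2}
\subsection{The probability of $G$}\label{lll}
We prove \eqref{cost}. Let $\Theta=T^a$, where $a\geq\max(C_1,C_s)$ is a large constant depending on $(d,s,A)$. Put $r=s+2d$. Choose an integer $r_1\geq r$ and a number $\kappa$ so large that
\[
T^{1+r-r_1}\leq\Theta^{-C_s},\qquad R^{d+2-\kappa/2}\leq\Theta^{-C_s}.
\]

\underline{\emph{Step 1: Fields of finite range.}}
Let $\nu=2r_1+q+4d$. Take a real even function $\eta$, supported in the unit ball, whose Fourier transform is comparable to $\langle k\rangle^{-\nu}$. For instance, multiply the inverse Fourier transform of $\langle k\rangle^{-\nu}$ by an even positive definite bump function. With $R_j=2^jR$, define for $j\geq0$
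\[
\cv_j(x)=\check n_{\mathrm{in}}(x)\,\chi(x/R_j)+R_j^{-\kappa}\eta(x),
\]
where $\check n_{\mathrm{in}}$ is the inverse Fourier transform of $\nin$. The Fourier transform of $\check n_{\mathrm{in}}\cdot(\chi(\cdot/R_j)-\chi(\cdot/R_{j+1}))$ is real, and it is $\lesssim R_j^{-K}\langle k\rangle^{-K}$ for every $K$. Hence, for small $\alpha$,
\[
0\leq\widehat{\cv_j}-\widehat{\cv_{j+1}}\lesssim R_j^{-\kappa}\langle k\rangle^{-\nu},\qquad\sum_{j\geq0}\big(\widehat{\cv_j}-\widehat{\cv_{j+1}}\big)=\widehat{\cv_0}-\nin .
\]
On an enlarged probability space, let $\zeta_j$ be fields of the form \eqref{data} on $\Tb_L^d$ with spectra $\widehat{\cv_j}-\widehat{\cv_{j+1}}$. We take them independent of each other and of $\uin$, and put
\[
g=\uin+\sum_{j\geq0}\zeta_j,\qquad f=P_Tg .
\]
The field $g$ has spectrum $\widehat{\cv_0}$, so its covariance vanishes at distances larger than $2R$ on the torus. The covariance of $\zeta_j$, and the cross covariance of $g$ and $\zeta_j$, vanish at distances larger than $4R_j$.

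The field $f$ is admissible, and we take $m=\Eb|f(0)|^2$. Its covariance is the periodization of $P_T^2\cv_0$. The first term of $\cv_0$ is bounded in the Schwartz space uniformly in $T$. The second contributes $o(1)$ to the norm $\|\cdot\|_*$, since $\eta\in C_c^q$. So Proposition \ref{mom} applies to $f$, with $M$ depending only on $(d,\nin)$.

\smallskip
\underline{\emph{Step 2: The bad events.}}
Let $\mathcal Y\subset\Tb_L^d$ be a grid of spacing comparable to $1$, such that the unit balls around its points cover the torus. For $y\in\mathcal Y$ and $j\geq0$, let
\begin{align*}
\mathcal B_y&=\big\{Z_{P_T(\mathbf 1_{B(y,6R)}g)}(y)>\Theta/2\big\}\cup\big\{\|g\|_{W^{r_1,\infty}(B(y,1))}>T^{1/2}\big\},\\
\mathcal B_{j,y}&=\big\{\|\zeta_j\|_{W^{r,\infty}(B(y,1))}>R_j^{d+1-\kappa/2}\big\}.
\end{align*}
By (A2), the hypothesis of Lemma \ref{local} at $y$ fails with probability at most $e^{-T}$. That lemma, Proposition \ref{mom} and (A2) give
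\[
\Pb(\mathcal B_y)\leq\pi_0:=T^{2C_0+1}\Theta^{-2},\qquad\Pb(\mathcal B_{j,y})\leq\exp(-R_j^{2d+1}).
\]
We choose $a$ so large that $\pi_0R^d\leq\alpha^{A+1}$.

Suppose that none of these events occurs. Then $|g|\leq T^{1/2}$ everywhere, so $|f|\leq T$. By Lemma \ref{local}, $Z_f(y)\leq\Theta$ for all $y\in\mathcal Y$, so all points are good. Also,
\[
\|\uin-f\|_{W^{r,\infty}}\leq\|(1-P_T)g\|_{W^{r,\infty}}+\sum_j\|\zeta_j\|_{W^{r,\infty}}\lesssim T^{\frac12+r-r_1}+R^{d+1-\kappa/2},
\]
and this is at most $\Theta^{-C_s}$. Proposition \ref{exist} gives a smooth solution with
\[
|\partial^\beta u|\leq C_sT^{3d+2|\beta|}+1\leq\alpha^{-7d-4|\beta|}\qquad(|\beta|\leq s).
\]
Thus $G$ occurs.

\smallskip
\underline{\emph{Step 3: The local lemma.}}
The event $\mathcal B_y$ is determined by $g$ on $B(y,6R)$, and $\mathcal B_{j,y}$ is determined by $\zeta_j$ on $B(y,1)$. We call $\mathcal B_y$ and $\mathcal B_{y'}$ adjacent if $y$ and $y'$ are within distance $14R$ on the torus. We call $\mathcal B_{j,y}$ adjacent to $\mathcal B_{y'}$ and to $\mathcal B_{j,y'}$ if they are within distance $12R_j$. The fields are jointly Gaussian. By Step 1, each event is therefore independent of the $\sigma$-algebra generated by all the other events not adjacent to it.

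Give $\mathcal B_y$ the weight $2\pi_0$, and $\mathcal B_{j,y}$ the weight $\xi_j=\exp(-R_j^{d+1})$. The hypotheses of (A5) then follow from the two inequalities
\begin{gather*}
\pi_0\leq2\pi_0(1-2\pi_0)^{CR^d}\prod_j(1-\xi_j)^{CR_j^d},\\
\exp(-R_j^{2d+1})\leq\xi_j(1-2\pi_0)^{CR_j^d}(1-\xi_j)^{CR_j^d},
\end{gather*}
which hold for small $\alpha$. We apply (A5) to the events $\mathcal B_y$ and $\mathcal B_{j,y}$ with $j\leq j_1$, and let $j_1\to\infty$. This gives
\[
\Pb(G)\geq\Big((1-2\pi_0)\prod_j(1-\xi_j)\Big)^{CL^d}\geq\exp(-\alpha^AL^d).
\]

\subsection{The conditioned covariance}
We now prove \eqref{limit2}. Reset $\Theta=T^a$, with $a=\max(C_1,2C_0,40)$, and let $s_0(d)$ be an integer with $s_0\geq12a$. Since \eqref{cost} holds for every $A$, we may take $A$ as large as we wish.

By \eqref{cost} and (A4), there is a coupling of $(g_k)$ with a sequence $(g_k')$, whose law is that of $(g_k)$ conditioned on $G$, such that
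\[
\Eb\sum_k|g_k-g_k'|^2\leq2\alpha^AL^d.
\]
Let $\uin$ and $\uin'$ be the corresponding data. Translate both by one independent uniform point of the torus. This preserves each marginal, since $G$ is translation invariant, and it makes the pair translation invariant. By Sobolev's inequality,
\begin{equation}\label{coupling}
\Eb\sup_{B(y,1)}|\uin-\uin'|^2\lesssim\alpha^A\qquad\text{for every }y .
\end{equation}

Let $f=P_T\uin$, and let $m$ and $V$ be as in Section \ref{sec1}. Let $w'$ solve \eqref{weq} with data $\uin'$. Because $\uin'$ is conditioned on $G$, we have $|\partial^\beta w'|\leq T^{7d+4|\beta|}$ for $|\beta|\leq s$. Put $\rho=\Theta^{12}$, and consider the conditions
\begin{enumerate}
\item $|\uin(x)|\leq T^{1/2}\langle x/\rho\rangle$ for all $x\in\Rb^d$;
\item $Z_f(y)\leq\Theta/2$ for all $y$ in a fixed $1$-net of $B(0,\rho)$;
\item $|\uin'-f|\leq\Theta^{-12}/2$ on $B(0,\rho)$.
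\end{enumerate}
We estimate their failure by (A2), Proposition \ref{mom} and \eqref{coupling}, respectively. For the third we also use $\Eb\sup_{B(y,1)}|\uin-f|^2=O(T^{-\infty})$. If $A$ is large, the total probability of failure is
\[
\lesssim\rho^d\Big(O(T^{-\infty})+(T^{C_0}/\Theta)^{26d}+\Theta^{24}\alpha^A\Big)\lesssim\Theta^{-d}.
\]

Suppose that all three conditions hold, and put $\widetilde f=P_T(\mathbf 1_{B(0,2\rho)}\uin)$. Then $|\widetilde f|\leq T$. By Lemma \ref{local}, every point of $B(0,\rho)$ is good for $\widetilde f$, and $|\uin'-\widetilde f|\leq\Theta^{-12}$ on this ball. The same lemma shows that the approximate solutions built from $f$ and $\widetilde f$ differ at $x=0$ by at most $(N+1)e^{-T/2}$. Proposition \ref{stab} now gives $|w'(t,0)-V(t,0)|\leq2\Theta^{-1}$.

On the exceptional event we use $|w'|\leq T^{7d}$ and $\|V(t,0)\|_4\lesssim1$. By translation invariance, for all $t$ and $x$,
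\[
\|w'(t,x)-V(t,x)\|_2\lesssim\Theta^{-1}+\Theta^{-d/4}T^{7d}\lesssim T^{-1}.
\]
The factor $e^{-2i\alpha mt}$ cancels in the covariance. Hence
\[
\Eb\big[u(t,x)\overline{u(t,0)}\,\big|\,G\big]=\Eb\,w'(t,x)\overline{w'(t,0)}=\Gamma_L(t,x)+O(T^{-1}),
\]
and \eqref{limit2} follows from Proposition \ref{ident}. \qed

\subsection{Proof of Corollary \ref{main3}}
On $G$, the bounds \eqref{defG} and the equation control the space and time derivatives of $u$ uniformly in $L$. Tightness follows from the Arzel\`a--Ascoli theorem. The equation, the bounds and translation invariance pass to every limit, and so does \eqref{limit2}, since $u$ is bounded.

The periodic Gaussian data converge in law, locally uniformly, to $\uin^\infty$. Hence the couplings in \eqref{coupling}, taken with $A+1$ in place of $A$, are tight as well. A limit of these couplings has the stated property by Fatou's lemma. \qed

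\appendix
\section{Auxiliary results}\label{aux}
We list the standard facts used above. For (A1) see \cite{Jan97}. Fact (A2) is Gaussian concentration, and (A3) follows from Gaussian integration by parts.

\smallskip
\noindent(A1) Let $F$ belong to the sum of the Wiener chaoses of order at most $D$. Then $\|F\|_p\leq(p-1)^{D/2}\|F\|_2$ for $p\geq2$. If $h$ is a unit Cameron--Martin vector, then $\|\partial_hF\|_2\leq\sqrt D\,\|F\|_2$.

\smallskip
\noindent(A2) If $\mathbf X$ is a centered Gaussian vector in a Hilbert space with $\Eb\|\mathbf X\|^2\leq1$, then $\Pb(\|\mathbf X\|>\lambda)\leq Ce^{-\lambda^2/C}$. We apply this to Sobolev norms on unit balls, together with Sobolev's inequality and union bounds.

\smallskip
\noindent(A3) Let $\mathbf X,\mathbf X'$ be independent standard Gaussian vectors, and let $F,H$ be polynomials. Then
\[
\Eb F\overline H-\Eb F\,\Eb\overline H=\int_0^1\Eb\Big[\nabla F(\mathbf X)\cdot\overline{\nabla H\big(\theta\mathbf X+\sqrt{1-\theta^2}\,\mathbf X'\big)}\Big]\dd\theta .
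\]

\smallskip
\noindent(A4) (Talagrand \cite{Tal96}.) Let $\mathbf X$ be a sequence of independent standard Gaussians, and let $G$ be an event of positive probability determined by $\mathbf X$. Then $\mathbf X$ can be coupled with a sequence $\mathbf X'$, whose law is that of $\mathbf X$ conditioned on $G$, so that $\Eb\|\mathbf X-\mathbf X'\|_{\ell^2}^2\leq2\log(1/\Pb(G))$.

\smallskip
\noindent(A5) (Lov\'asz local lemma, \cite[Lemma 5.1.1]{AS16}.) Let $\mathcal B_i$ be finitely many events, indexed by the vertices of a graph. Suppose that each $\mathcal B_i$ is independent of the $\sigma$-algebra generated by the other events not adjacent to it. If there are $\xi_i\in[0,1)$ with $\Pb(\mathcal B_i)\leq\xi_i\prod_{j\sim i}(1-\xi_j)$ for all $i$, then $\Pb(\bigcap_i\mathcal B_i^c)\geq\prod_i(1-\xi_i)$.

\end{document}
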